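\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}
\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}

\begin{document}

\title[Universality of knot Floer homology]{Universality of Knot Floer Homology on a Fixed Number of Strands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the top group of knot Floer homology can carry out any linear-space computation on closures of braids with a fixed number of strands. As a result, its rank along the powers of a braid need not satisfy a linear recurrence, comparing two such sequences of ranks is undecidable, and computing knot Floer homology is $\PSPACE$-complete for closed $N$-braids with $N$ fixed. The main topological step turns any cyclic chain of sutured handlebodies into the complement of a Seifert surface of a closed braid.
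\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Knot Floer homology, due to Ozsv\'ath and Szab\'o \cite{OSknot} and to Rasmussen \cite{Ras}, assigns to an oriented link $K\subset S^3$ a bigraded vector space $\HFK(K)$ over $\F_2$ which refines the Alexander polynomial. Much of its topological content lies in the highest nonzero Alexander grading. For a knot this grading is the genus \cite{OSgenus}, and the group in this grading has dimension one exactly when the knot is fibered \cite{Ghi,Ni}. We write $r(K)$ for the dimension of this \emph{top group}, and $r(\omega)$ when $K$ is the closure of a braid $\omega$.

Knot Floer homology can be assembled from local pieces. Following the model of bordered Floer homology \cite{LOT}, Petkova and V\'ertesi \cite{PV} attached bimodules to tangles so that gluing becomes tensor product. Another such theory was built by Ozsv\'ath and Szab\'o \cite{OSbord}. For the Alexander, Jones and HOMFLY polynomials, locality has two familiar consequences. Their values on the powers of a braid satisfy a linear recurrence, and on a fixed number of strands they can be computed in polynomial time \cite{MS}; see also \cite{Bur,Li}. It is natural to ask how much of this survives categorification. Petkova and V\'ertesi proposed their theory as a way to study the rank of knot Floer homology for periodic knots, and they named periodic knots and knots of small bridge number as promising targets for computation. Some regularity is known. Knot Floer homology stabilizes as twists are added at a crossing \cite{LC}, and there are rank inequalities for knots with a symmetry of order two \cite{Hen,BP}. For Khovanov homology, Przytycki and Silvero \cite{PS} conjectured a polynomial-time algorithm on any fixed number of strands, and Kelom\"aki and Sch\"utz \cite{KS} found one on three strands.

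We prove that for knot Floer homology the first consequence fails, and that the second fails unless $\mathsf P=\PSPACE$. Both failures come from a realization theorem, which prescribes the difference between the top ranks of two families of closed braids almost arbitrarily.

\subsection{The realization theorems}

A \emph{pattern} is a word $p=p_1\cdots p_n$ in the letters $0,1,\star$. A binary word \emph{matches} $p$ if it is obtained from $p$ by replacing each $\star$ with $0$ or $1$. Space bounds always refer to deterministic Turing machines.

\begin{theorem}\label{thm:main}
Let $\cL$ be a set of binary words that is decidable in linear space. There are an integer $N$, braids $\zeta,\zeta'\in B_N$, and pure braids $\omega_0,\omega_1,\omega_\star\in B_N$ with the following property. For every pattern $p$, put $\omega_p=\omega_{p_1}\cdots\omega_{p_n}$. Then the closures of $\zeta\omega_p$ and $\zeta'\omega_p$ are knots, and
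\[
r(\zeta'\omega_p)-r(\zeta\omega_p)=2\cdot\#\{x\in\cL : x\text{ matches }p\}.
\]
\end{theorem}

\begin{corollary}\label{cor:function}
Let $f\colon\Z_{>0}\to\Z_{\geq0}$ be computable in space $O(n)$ and bounded by $C^n$ for some $C$. There are braids $\zeta,\zeta',\omega$ on the same number of strands such that, for all $n\geq 1$, the closures of $\zeta\omega^n$ and $\zeta'\omega^n$ are knots and
\[
r(\zeta'\omega^n)-r(\zeta\omega^n)=2f(n).
\]
\end{corollary}

For example, one can arrange that the two ranks differ exactly when $n$ is prime.

\begin{corollary}\label{cor:undecidable}
There are an integer $N$ and a pure braid $\omega\in B_N$ for which the following problem is undecidable: given $\zeta,\zeta'\in B_N$ whose closures are knots, determine whether $r(\zeta\omega^n)=r(\zeta'\omega^n)$ for all $n\geq0$.
\end{corollary}

\begin{corollary}\label{cor:pspace}
There is an integer $N$ for which the following problem is $\PSPACE$-complete: given two words in the generators of $B_N$ whose closures are knots, determine whether their top groups have the same dimension.
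\end{corollary}

Thus, unless $\mathsf P=\PSPACE$, knot Floer homology cannot be computed in polynomial time for closed $N$-braids. These diagrams have bounded bridge number, girth and treewidth.

For periodic knots we obtain the following. Given a set $\cF$ of nonempty binary words, call a cyclic word $x\colon\Z/n\to\{0,1\}$ \emph{$\cF$-free} if none of its factors $x_{i+1}\cdots x_{i+\ell}$ with $\ell\leq n$ belongs to $\cF$.

\begin{theorem}\label{thm:periodic}
Let $\cF$ be decidable in linear space. There are an integer $N$ and braids $\omega,\omega'\in B_N$, whose closures are knots, such that for all $n\geq2$
\[
r\big((\omega')^n\big)-r(\omega^n)=2\cdot\#\{x\colon\Z/n\to\{0,1\} : x\text{ is $\cF$-free}\}.
\]
In particular, there is a braid $\omega$ on some number $N$ of strands, whose closure is a knot, such that the sequence $r(\omega^{kN+1})$, $k\geq 1$, satisfies no linear recurrence with constant coefficients.
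\end{theorem}

When $n$ is coprime to $N$, the closures in Theorem \ref{thm:periodic} are $n$-periodic knots.

The proofs have two independent parts. We first build sutured Heegaard diagrams out of polygons that meet only at corners. Their differentials simulate a Turing machine on a circular tape, and a single large polygon reads off the result. The corresponding sutured manifolds are cyclic chains of handlebodies taken from a finite list. We then show that every such chain is, up to product handles, the complement of a Seifert surface of a closed braid, with one fixed braid for each handlebody on the list. (See Theorem \ref{thm:braiding} for the precise statement.)

\subsection{Further remarks}

Corollary \ref{cor:function} is close to optimal. Every sequence $r(\zeta\omega^n)$ is exponentially bounded, by the Kauffman state model \cite{OSalt}, and is computable in space polynomial in $n$; see Section \ref{sec:proofs}. On the other hand, our results concern the top group, and hence $\HFK$ as a graded space. They do not determine the behavior of its total rank. We also make no attempt to estimate $N$, which is very large.

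For a knot of genus $g>1$, the top group is isomorphic to $\mathit{HF}^+$ of the zero-surgery in an extremal $\mathrm{Spin}^c$ structure \cite[Corollary 4.5]{OSknot}. So the same phenomena occur for closed $3$-manifolds of bounded Heegaard genus.

Several ingredients have close precedents. The passage from sutured manifolds to top groups is due to Ni \cite{Ni} and Juh\'asz \cite{J2}. The simulation of a machine by reversible local moves follows Lewis and Papadimitriou \cite{LP}, and its Boolean form follows Gopalan, Kolaitis, Maneva and Papadimitriou \cite{GKMP}; see \cite{Wro} for versions of bounded width. Our chain complexes are variants of independence complexes of graphs. These appear in extreme Khovanov homology \cite{GMS}, and their homology is known to be hard to compute \cite{CK}. The movies in Section \ref{sec:braiding} come from the theory of braid foliations \cite{BF}. The idea of drilling a sutured manifold until it becomes a product is modeled on the partial open books of Honda, Kazez and Mati\'c \cite{HKM}, with crossingless matchings in the role of dividing sets. No contact geometry is needed in the proof.

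\subsection{Organization}

Section \ref{sec:prelim} recalls what we need about sutured manifolds and braided surfaces. In Section \ref{sec:graphs} we encode a computation in a combinatorial chain complex, and in Section \ref{sec:polygons} we find this complex inside a sutured Heegaard diagram. Section \ref{sec:braiding} proves the braiding theorem. The results stated above are deduced in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Sutured manifolds}

All homology groups have coefficients in $\F_2$. We regard the sutures of a sutured manifold $(M,\gamma)$ as curves dividing $\partial M$ into $R_+$ and $R_-$. For balanced sutured manifolds and their Floer homology $\SFH$ we refer to \cite{J1}. The dimension of $\SFH$ does not depend on the orientation of $M$.

A \emph{product disk} is a properly embedded disk that meets $\gamma$ in two points. To decompose along it, we cut $M$ open and join the two points by a new arc of sutures on each copy of the disk. The inverse operation attaches a \emph{product $1$-handle}. A \emph{trivial ball} is a ball with one suture. We call two sutured manifolds \emph{equivalent} if they are related by these two operations and by adding or deleting trivial ball components. Equivalent balanced sutured manifolds have isomorphic $\SFH$ \cite[Lemma 9.13]{J1}. A sutured manifold equivalent to a trivial ball is a product \cite{Gab}.

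For a Seifert surface $R$, let $S^3(R)$ be the complementary sutured manifold.

\begin{theorem}[{\cite[Theorem 1.5 and Remark 1.6]{J2}, \cite[Proposition 2.9]{Ni}}]\label{thm:top}
Let $R$ be a connected Seifert surface for an oriented link $K$ with $|K|$ components. Then $\SFH(S^3(R))$ is isomorphic to the part of $\HFK(K)$ in Alexander grading $(|K|-\chi(R))/2$.
\end{theorem}

By the adjunction inequality \cite{OSknot}, $\HFK(K)$ vanishes in all higher Alexander gradings. Hence $r(K)=\dim\SFH(S^3(R))$ whenever the right hand side is nonzero.

\subsection{Band words}

A \emph{band word} $w$ is a word in the band generators $\sigma_{ij}^{\pm1}$ of $B_N$, $1\leq i<j\leq N$; see \cite{Rud,BKL}. Its closure bounds a Seifert surface $R(w)$, made of $N$ parallel disks and one half-twisted band for each letter. To \emph{double} a letter is to replace it by its square.

\begin{lemma}\label{lem:double}
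Doubling a letter does not change the equivalence class of $S^3(R(w))$. By doubling letters, any band word can be turned into a pure braid. If $R(w)$ is connected, then $w$ can also be turned in this way into a braid whose closure is a knot.
\end{lemma}

\begin{proof}
Doubling a letter plumbs a Hopf band onto $R(w)$, which changes the complement by a product $1$-handle \cite{Gab}. Doubling every letter gives a pure braid. Now suppose that $R(w)$ is connected. If the two edges of every band lie on the same component of $\partial R(w)$, then so do all boundary arcs of any one disk, and so $\partial R(w)$ is connected. Otherwise, doubling a band whose edges lie on different components lowers the number of components.
\end{proof}

\section{Constraint graphs and their complexes}\label{sec:graphs}

\subsection{Constraint graphs}

\begin{definition}
A \emph{constraint graph} $\Gamma$ is a finite graph, with multiple edges allowed but without loops or isolated vertices, together with
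\begin{itemize}
\item[-] a \emph{type} $\tau\in\{0,1\}$ for each edge;
\item[-] a set of \emph{frozen} vertices;
\item[-] a cyclic order of the edges at each vertex.
\end{itemize}
A \emph{state} is a function $\phi$ from the vertices to $\{0,1\}$ such that every edge of type $\tau$ has at least one end with value $\tau$.
\end{definition}

Let $C(\Gamma)$ be the vector space spanned by the states. If $\phi(v)=0$, let $\phi^v$ be the function obtained by changing this value to $1$. Define $\partial\phi=\sum\phi^v$, summed over the unfrozen vertices $v$ for which $\phi(v)=0$ and $\phi^v$ is a state. If $\phi$ and $(\phi^u)^v$ are states, then so are $\phi^u$ and $\phi^v$. Thus $\partial^2=0$.

For the rest of this section, fix a set $\cF$ of nonempty binary words that is decidable in linear space, and an integer $n\geq2$. Indices $i$ lie in $\Z/n$. An \emph{input} is a sequence $\xi=(\xi_i)$ of nonempty subsets of $\{0,1\}$. It is \emph{good} if every $\xi_i$ is a singleton and the resulting cyclic word is $\cF$-free. For a pattern $p$ of length $n$, let $c(p)$ be the number of $\cF$-free cyclic words $\Z/n\to\{0,1\}$ that match $p$.

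\subsection{A rewriting system}

By tape compression, $\cF$ is recognized by a deterministic machine of the following form. It uses only the tape cells occupied by its input. Each cell holds a read-only bit and a work symbol, and the first and last cells carry read-only left and right marks. The machine starts in a state $q_0$ on the last cell and begins by erasing the work symbols, so their initial values are irrelevant. It reaches its accepting state, from which there are no transitions, exactly when the bits spell a word in $\cF$.

Let $\Lambda$ be the finite alphabet consisting of a blank $\square$, a letter $\dagger$, and all possible contents of a tape cell, including the state of the machine if the head is there. The \emph{alarm letters} are $\dagger$ and the letters carrying the accepting state. A \emph{block} is a word describing a configuration of the machine. Thus a block has one left mark, at its beginning, one right mark, at its end, and one head.

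A \emph{rule} is a pair $ab\leftrightarrow cd$ of two-letter words together with a \emph{guard} $G\subset\{0,1\}$. Given an input $\xi$, the rule may be applied in either direction at positions $i,i+1$ of a cyclic word $\Z/n\to\Lambda$, provided that $G\subset\xi_{i+1}$. We use the following rules, where $a$ is any letter.
\begin{enumerate}
\item[(R0)] $a\square\leftrightarrow a\dagger$, with guard $\{0,1\}$.
\item[(R1)] $a\square\leftrightarrow ad$, with guard $\{e\}$, where $d$ is a one-letter block with bit $e$ and state $q_0$.
\item[(R2)] $c\square\leftrightarrow c'd$, with guard $\{e\}$. Here $c$ carries a right mark and the state $q_0$, and $c'$ is $c$ with both removed. The letter $d$ carries the bit $e$, a right mark, no left mark, and the state $q_0$.
\item[(R3)] The transitions of the machine within a block, with empty guard. A transition that changes only one cell is padded with an arbitrary unchanged neighbor.
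\end{enumerate}

\begin{lemma}\label{lem:rewrite}
A word containing an alarm letter can be reached from $\square^n$ if and only if $\xi$ is not good.
\end{lemma}

\begin{proof}
If some $\xi_i=\{0,1\}$, apply (R0). If all $\xi_i$ are singletons and $\xi$ has a factor in $\cF$ of length at most $n$, copy this factor into a block using (R1) and (R2), and run the machine.

Now let $\xi$ be good. We claim that every reachable word is a cyclic concatenation of blanks and blocks, that the bits in the blocks agree with $\xi$, and that the machine accepts from none of the blocks. Rule (R0) never applies. In either direction, (R1) and (R2) delete a block or produce a starting configuration whose bits form a factor of $\xi$ of length at most $n$. The machine does not accept from such a configuration. Rule (R3) replaces a block by its successor or by one of its predecessors. Since the machine is deterministic, this does not affect whether it eventually accepts. The claim follows, and so no alarm letter appears.
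\end{proof}

\subsection{A Boolean formula}

Introduce Boolean variables $s_{i,a}$, $y_{i,\rho}$ and $h_i$, where $a\in\Lambda$ and $\rho$ is a rule. Introduce also symbols $x_i^0,x_i^1$, and declare $x_i^e$ to be true when $e\in\xi_i$. We treat these as constants and do not call them variables. Put $S_i=\{a : s_{i,a}\text{ is true}\}$, and call the position $i$ \emph{free} if all $y_{i-1,\rho}$ and $y_{i,\rho}$ are false. Impose the following conditions for each $i$.
\begin{enumerate}
\item[(C1)] At most one of the variables $y_{i-1,\rho}$, $y_{i,\rho}$ is true. If $i$ is free, then $|S_i|=1$.
\item[(C2)] If $y_{i,\rho}$ is true and $\rho$ is $ab\leftrightarrow cd$, then $(S_i,S_{i+1})$ is not a pair of singletons other than $(\{a\},\{b\})$ and $(\{c\},\{d\})$.
\item[(C3)] If $y_{i,\rho}$ is true, then $x_{i+1}^e$ is true for every $e$ in the guard of $\rho$.
\item[(C4)] If $h_i$ is true, then $i$ is free and $S_i$ consists of an alarm letter.
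\end{enumerate}
Write these conditions as a conjunction of clauses $\Phi=\bigwedge_i\Phi_i$, with no variable occurring twice in a clause. We may take the $\Phi_i$ to be translates of one formula, independent of $n$, with $\Phi_i$ involving only the indices $i$ and $i+1$. The $h_i$ occur only negated, and the $x_i^e$ occur only in the clauses $\neg y_{i-1,\rho}\vee x_i^e$.

In the \emph{initial assignment}, the $s_{i,\square}$ are true and all other variables are false. It satisfies each clause through a literal other than an $x_i^e$. Two solutions of $\Phi$ are \emph{adjacent} if they differ in one variable.

\begin{lemma}\label{lem:formula}
The initial assignment is joined by a path of solutions to a solution with some $h_i$ true if and only if $\xi$ is not good.
\end{lemma}

\begin{proof}
Cyclic words correspond to solutions with all $y_{i,\rho}$ and $h_i$ false. To apply a rule $\rho$ at $i,i+1$, make $y_{i,\rho}$ true, move $(S_i,S_{i+1})$ along the path
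\[
(\{a\},\{b\}),\quad(\emptyset,\{b\}),\quad(\emptyset,\emptyset),\quad(\{c\},\emptyset),\quad(\{c\},\{d\})
\]
or its reverse, and make $y_{i,\rho}$ false again. Once an alarm letter appears at $i$, we can make $h_i$ true.

Conversely, assign a cyclic word to every solution, by reading $S_i$ at the free positions and the left side of $\rho$ wherever $y_{i,\rho}$ is true. A variable $s_{i,a}$ can only change when $i$ is not free, and then the word is unaffected. By (C2) and (C3), changing $y_{i,\rho}$ either preserves the word or applies a permitted rule. If $h_i$ is true, the word has an alarm letter at $i$. Now apply Lemma \ref{lem:rewrite}.
\end{proof}

\subsection{The graph associated to a pattern}\label{ssec:graph}

Given a pattern $p$ of length $n$, we build a constraint graph $\Gamma_p$. Start with
\begin{itemize}
\item[-] two \emph{literal vertices} $z$ and $\neg z$ for each variable $z$, joined by an edge of type $0$, except that for $z=h_i$ we keep only $\neg h_i$;
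\item[-] two frozen \emph{input vertices} $x_i^0$ and $x_i^1$ for each $i$, joined by an edge of type $1$;
\item[-] a \emph{clause vertex} for each clause of each $\Phi_i$, joined by edges of type $0$ to the literal and input vertices occurring in the clause.
\end{itemize}
Each of these vertices has an index $i\in\Z/n$. Let $I$ be the set of literal vertices that are true in the initial assignment, and let $U$ consist of the other literal vertices and the clause vertices. Each $u\in U$ has an edge of type $0$ to a vertex in $I$. Add parallel copies of this edge, and choose the cyclic order at $u$, so that of any two consecutive edges at least one goes to $I$.

Next add an unfrozen vertex $t$, the \emph{probe}. Join each $v\in I$ to $t$ by edges of type $1$, placed so that they alternate with the other edges at $v$. If $p_i\neq\star$, also join $x_i^{p_i}$ to $t$ by an edge of type $1$. Order the edges at $t$ by the index of their other end. We make all remaining choices in the same way for every $i$, so that the graph at index $i$ depends only on $p_i$. This completes $\Gamma_p$. Let $\Gamma_p'$ be the same graph with $t$ frozen.

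\begin{proposition}\label{prop:count}
We have $H_*(C(\Gamma_p))\neq0$ and
\[
\dim H_*(C(\Gamma_p'))-\dim H_*(C(\Gamma_p))=2c(p).
\]
\end{proposition}

\begin{proof}
A state $\phi$ determines an input by $\xi_i=\{e : \phi(x_i^e)=1\}$. Both complexes split as direct sums over inputs. Fix $\xi$, and let $C_\xi$ be the subcomplex spanned by the states with input $\xi$ and $\phi(t)=1$. It is the same for both graphs. Let $g_\xi\in C_\xi$ be the state with value $1$ on $I$ and value $0$ on $U$. It is a cycle, and we claim that it is nonzero in homology exactly when $\xi$ is good.

Let $D_\xi\subset C_\xi$ be spanned by the states in which every clause vertex has a neighbor with value $1$. This is a subcomplex. Filter $C_\xi/D_\xi$ by the number of literal vertices with value $1$. In the associated graded complex only clause vertices change their values, and those with no neighbor of value $1$ do so independently. Each summand is therefore a tensor product of one or more copies of the acyclic complex $\F_2\to\F_2$. Thus $D_\xi\to C_\xi$ is a quasi-isomorphism.

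A state in $D_\xi$ is a partial assignment of the variables which gives every clause a true literal and makes no $h_i$ true. The differential assigns one more variable. Let $X_\xi$ be the union of the faces of the Boolean cube all of whose vertices solve $\Phi$, and let $Y_\xi\subset X_\xi$ be the union of the faces on which some $h_i$ is identically true. Then $D_\xi$ is the cellular chain complex of $(X_\xi,Y_\xi)$, and $g_\xi$ is the initial vertex. So $g_\xi$ is a boundary exactly when its component of $X_\xi$ meets $Y_\xi$. The claim follows from Lemma \ref{lem:formula}.

A state with $\phi(t)=0$ has value $1$ on $I$, and hence value $0$ on $U$. So there is exactly one such state $e_\xi$ with input $\xi$ if $p_i\in\xi_i$ whenever $p_i\neq\star$, and there is none otherwise. We have $\partial e_\xi=0$ in $C(\Gamma_p')$ and $\partial e_\xi=g_\xi$ in $C(\Gamma_p)$. Therefore $\xi$ contributes $2$ to the difference of dimensions if $e_\xi$ exists and $\xi$ is good, and contributes $0$ otherwise. This proves the formula.

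Finally, take all $\xi_i=\{0,1\}$. Then $e_\xi$ exists and $g_\xi=\partial b$ for some $b\in C_\xi$. The cycle $e_\xi+b$ is not a boundary in $C(\Gamma_p)$, because $e_\xi$ occurs in no boundary.
\end{proof}

\section{Polygon diagrams}\label{sec:polygons}

\subsection{The diagram associated to a constraint graph}\label{ssec:diagram}

Let $\Gamma$ be a constraint graph. For each vertex $v$, take an oriented polygon $P_v$ with $4\deg v$ sides, labeled alternately $\alpha$ and $\beta$. If we view $P_v$ as a domain in a Heegaard diagram, its corners belong alternately to the initial and to the final generator. We say that these corners have \emph{type} $0$ and \emph{type} $1$, respectively.

Divide the corners into groups of four consecutive ones, one group for each edge at $v$, in the given cyclic order. Among the first two corners of each group, choose the one whose type is the type of the edge. For each edge $uv$, identify the chosen corners of $P_u$ and $P_v$, so that the polygons occupy opposite quadrants. Their $\alpha$-sides then continue one another, as do their $\beta$-sides. We call these corners \emph{shared} and the others \emph{private}. No side has two shared corners. Hence the sides join up into \emph{lines}, each made of one or two sides, and there are equally many $\alpha$-lines and $\beta$-lines.

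Thicken the union of the polygons to an oriented surface, and remove one or more small disks from the interior of each frozen polygon. Call the result $F$. Extend each line at both ends to a properly embedded arc of $F$. Finally, attach a $1$-handle to $F$ at the two ends of each arc, and close up the arc along the core of this handle. We obtain a sutured Heegaard diagram $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$. Its intersection points are the corners, and its regions disjoint from $\partial\Sigma$ are the unfrozen polygons. The diagram is balanced. It has no nonzero periodic domains, because every curve has a segment with regions meeting $\partial\Sigma$ on both sides. Let $M(\Gamma)$ be the sutured manifold it defines.

The $2$-handle attached along each curve cancels the $1$-handle over which that curve runs. This identifies $M(\Gamma)$ with $F\times[-1,1]$. Its sutures are obtained from $\partial F\times\{0\}$ by band surgery, within the boundary, along the arcs
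\begin{equation}\label{eq:sutures}
(a\times\{-1\})\cup(\partial a\times[-1,0])\qquad\text{and}\qquad(b\times\{1\})\cup(\partial b\times[0,1]),
\end{equation}
where $a$ runs over the $\alpha$-arcs and $b$ over the $\beta$-arcs of $F$.

\subsection{Generators}

Let $\x$ be a generator, and let $s$ be a side of a polygon, lying in a line $\ell$. Removing the interior of $s$ cuts $\ell$ into two parts, each containing one end of $s$. Exactly one part contains a point of $\x$. The \emph{value} of $s$ is the type of the end of $s$ in that part. The values of all the sides determine $\x$.

A corner $c$ of type $\tau$ belongs to $\x$ if and only if all $\alpha$-sides at $c$ have value $\tau$, and also if and only if all $\beta$-sides at $c$ have value $\tau$. If $c$ is shared, then at least one of its $\alpha$-sides and at least one of its $\beta$-sides have value $\tau$. We obtain the following rules.
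\begin{enumerate}
\item[(V1)] The two sides at a private corner have the same value.
\item[(V2)] Let $c$ be shared by $P_u$ and $P_v$. If the two sides of $P_v$ at $c$ have the same value, then so do the two sides of $P_u$ at $c$.
\item[(V3)] If moreover $c$ has type $\tau$ and these sides of $P_v$ have value $1-\tau$, then the sides of $P_u$ at $c$ have value $\tau$.
\end{enumerate}
Call $\x$ \emph{pure} if, on each polygon, all sides have the same value. By the same observations, recording these values gives a bijection between the pure generators and the states of $\Gamma$.

\subsection{The differential}

\begin{lemma}\label{lem:differential}
The differential counts, with coefficient one, the pairs of generators $\x,\y$ such that the sides of one unfrozen polygon all have value $0$ for $\x$ and value $1$ for $\y$, and all other sides have the same value for both. In particular, the sutured Floer complex is the direct sum of $C(\Gamma)$ and the subcomplex spanned by the generators that are not pure.
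\end{lemma}

\begin{proof}
A nonnegative domain from $\x$ to $\y$ is a sum $\sum m_vP_v$ of unfrozen polygons with $m_v\geq0$. At a corner $c$ of type $0$, the sum of the $m_v$ with $c\in P_v$ is the coefficient of $c$ in $\x-\y$. At a corner of type $1$ it is the coefficient in $\y-\x$. Hence the domain is a disjoint union of polygons, whose corners of type $0$ form $\x\setminus\y$ and whose corners of type $1$ form $\y\setminus\x$.

In the index formula of \cite{Lip}, a $2k$-gon contributes Euler measure $1-k/2$ and point measure $k/2$. So the domains of index one are the single polygons. An embedded polygon with convex corners that contains no further points of $\x$ or $\y$ has an odd number of holomorphic representatives \cite[Lemma 9.11]{Ras}. Moving from the corners of type $0$ of $P_v$ to those of type $1$ changes the values of the sides of $P_v$ from $0$ to $1$ and changes no other values. Conversely, two generators whose values are related in this way differ by such a move.
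\end{proof}

We have no control over the homology of the summand spanned by the generators that are not pure. The probe was designed so that this summand cancels from the comparison.

\begin{proposition}\label{prop:sutured}
For every pattern $p$ of length $n\geq2$, we have $\SFH(M(\Gamma_p))\neq0$ and
\[
\dim\SFH(M(\Gamma_p'))-\dim\SFH(M(\Gamma_p))=2c(p).
\]
\end{proposition}

\begin{proof}
The two complexes have the same generators, and their differentials differ only in the terms given by $P_t$. Suppose that such a term starts at $\x$, so that all sides of $P_t$ have value $0$. We show that $\x$ is pure.

By (V1), the value is constant between consecutive shared corners of a polygon. For $v\in I$, every second shared corner of $P_v$ has type $1$ and is shared with $P_t$. By (V3), all sides of $P_v$ have value $1$. For $u\in U$, of any two consecutive shared corners of $P_u$, one has type $0$ and is shared with a polygon $P_v$ with $v\in I$. So all sides of $P_u$ have value $0$. Finally, by (V1) and (V2), the value along the polygon of $x_i^e$ can only change at the one corner shared with the polygon of $x_i^{1-e}$. A cyclic sequence cannot change exactly once, so this value is constant too.

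Thus the summands spanned by the generators that are not pure agree. The result follows from Lemma \ref{lem:differential} and Proposition \ref{prop:count}.
\end{proof}

\section{Braiding a chain of sutured handlebodies}\label{sec:braiding}

\subsection{Cells}

A \emph{marked disk} is an oriented disk with a positive even number of marked points on its boundary, and with the boundary arcs between them labeled alternately $+$ and $-$. A marked point is \emph{axial} if the label changes there from $-$ to $+$ as we follow the oriented boundary. Fix a finite disjoint union $E$ of marked disks, with a distinguished axial point $e_0$.

\begin{definition}
A \emph{cell} is a connected oriented handlebody $H$ together with
\begin{itemize}
\item[-] disjoint copies $E_0$ of $-E$ and $E_1$ of $E$ in $\partial H$;
\item[-] sutures $\gamma$ which end at the marked points and divide the rest of $\partial H$ into $R_+$ and $R_-$, in agreement with the labels.
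\end{itemize}
We require that $\chi(R_+)=\chi(R_-)$ and that one arc $\gamma_0$ of $\gamma$ joins the two copies of $e_0$.
\end{definition}

Given cells $H_1,\dots,H_s$ and a nonempty sequence $\mathbf a=(a_1,\dots,a_n)$ of indices, glue $H_{a_1},\dots,H_{a_n}$ cyclically, each $E_1$ to the next $E_0$. The arcs $\gamma_0$ form a closed suture. Attach a $2$-handle $D^2\times[-1,1]$ along this suture, delete the suture, and add the two faces of the handle to $R_+$ and $R_-$. Call the resulting sutured manifold $M(\mathbf a)$.

\begin{theorem}\label{thm:braiding}
For any cells $H_1,\dots,H_s$, there are an integer $N$ and band words $w_1,\dots,w_s$ on $N$ strands such that, for every $\mathbf a$, the surface $R=R(w_{a_1}\cdots w_{a_n})$ is connected and $S^3(R)$ is equivalent to $M(\mathbf a)$.
\end{theorem}

We will split $S^3$ along a surface that contains a closed braid. We first make one side equivalent to $M(\mathbf a)$, and then make the other side a product.

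\subsection{Movies}\label{ssec:movies}

Let $A\subset S^3$ be an unknot. Identify each page of its open book with the unit disk $D$, so that $A=\partial D$. Choose $2N$ points on $A$, and color the arcs between them alternately black and white. Label the initial point of each black arc $-$ and its terminal point $+$.

A \emph{picture} is a system of $N$ disjoint chords in $D$ ending at these points, with a \emph{midpoint} chosen on each chord. Every chord joins a $-$ to a $+$, and its two halves inherit these signs. The chords cut $D$ into black and white \emph{regions}. A region is \emph{small} if it is bounded by one chord and one arc of $A$.

Choose two different chords bounding a region, and an arc in the region that joins two of their halves with the same sign $\epsilon$. Surgery along this arc is a \emph{move of sign $\epsilon$}. Each new chord contains exactly one midpoint, so the result is again a picture. A move splits one region and merges two regions of the other color. Its inverse is a move of the same sign. A \emph{movie} is a finite sequence of moves and isotopies.

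Play a movie that ends at its initial picture once around the pages. The chords sweep out a closed surface, with one saddle for each move, and the midpoints sweep out a closed $N$-braid $K$ on it. The halves of the chords sweep out two Seifert surfaces $R_+$ and $R_-$ for $K$. The black and white regions sweep out sutured manifolds $B$ and $W$, both with sutures $K$, whose union is $S^3$.

The surface $R_-$ meets a regular page in $N$ disjoint arcs from $A$ to $K$, and each of its saddles exchanges the ends of two such arcs. This is the standard description of a surface $R(w)$ by its intersections with the pages \cite{BF}. The band word $w$ has one letter for each move of sign $-$, determined by the two arcs and the side from which they are joined. Concatenating movies concatenates their words. If $W$ is a product, then $S^3(R_-)\cong B$.

We can \emph{drill} a black arc by removing its neighborhood from $B$ and putting one meridional suture on the new annulus. Let $B^\circ$ be the result of drilling all black arcs. In $B^\circ$ each black region becomes a marked disk. Its marked points are the midpoints of its chords and of its black arcs, the latter being the axial ones. In particular, a small region becomes a product disk, and decomposing along it undoes the drilling of its arc. Therefore:
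\begin{equation}\label{eq:drill}
\parbox{0.85\textwidth}{\emph{Drilling any collection of arcs, each of which bounds a small region at some time, does not change the equivalence class of $B$.}}
\end{equation}
We define $W^\circ$ in the same way, and the same statement holds for $W$.

\subsection{The black side}

\begin{lemma}\label{lem:black}
There are a picture $\mathcal P$ and, for each cell $H_a$, a movie from $\mathcal P$ to itself, such that:
\begin{enumerate}
\item for the concatenation of movies given by any $\mathbf a$, the manifold $B$ is equivalent to $M(\mathbf a)$;
\item in each movie, every black arc, with at most one exception, bounds a small region at some time;
\item each movie has equally many moves of the two signs.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: slicing a cell.} Let $H$ be a cell. The union $E_0\cup\gamma_0\cup E_1$ has a neighborhood consisting of disks in the connected surface $\partial H$. So we may identify $H$ with the union of $E\times[0,1]$ and $1$-handles attached along $\partial E\times(0,1)$, in such a way that $\gamma_0=\{e_0\}\times[0,1]$. Extend the height function so that it increases along each handle. Its regular level sets are unions of disks. A disk splits at the lower foot of each handle, and two disks merge at the upper foot.

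Isotope $\gamma$, keeping $\gamma_0$ and all endpoints fixed, so that it meets every component of every regular level set. This can be done by pushing a long finger of an arc other than $\gamma_0$, because $\gamma_0$ does not separate $\partial H\setminus(E_0\cup E_1)$. After a perturbation, $\gamma$ avoids the saddles, the height is Morse on $\gamma$, and all critical values are distinct. The regular level sets are now unions of marked disks.

At a minimum of $\gamma$, two marked points appear in a boundary arc of some sign $\epsilon$. Without changing the sutured manifold, we may instead let a disk with two marked points be born, and then merge it with the given disk along arcs of sign $\epsilon$. Maxima are treated likewise. Thus $H$ is described by a finite sequence of \emph{events} of the following kinds:
\begin{itemize}
\item[-] the birth or death of a disk with two marked points;
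\item[-] the splitting of a marked disk along an arc that joins two different boundary arcs of the same sign, or the inverse of such a splitting.
\end{itemize}
The point $e_0$ persists throughout. The sequence of events determines the cell, since an orientation preserving diffeomorphism of a marked disk that fixes the marked points is isotopic to the identity through such diffeomorphisms.

\emph{Step 2: placements.} A \emph{placement} of a union of marked disks is an injection of its axial points into $A$. We require that $e_0$ goes to a fixed point $o$, that the axial points of each disk appear in their cyclic order, and that the convex hulls in $D$ belonging to different disks are disjoint. We call these hulls polygons, allowing one or two vertices.

A \emph{slide} moves one vertex $x\neq o$ of a polygon $Q$ to an unused point $x'\in A$. We require that the hull of $Q\cup\{x'\}$ is disjoint from the other polygons, and that $x$ and $x'$ are cyclically adjacent among its vertices.

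We claim that any two placements are related by slides. Small motions of vertices are slides, so only the linear order of the vertices, starting from $o$, matters. Among the polygons not containing $o$, one of minimal span has consecutive vertices. Call it $Q$. The vertex following $Q$ can be slid to a point just before $Q$. By repeating this we move $Q$ to the end of the order, and we continue with the other polygons. Eventually the polygon containing $o$ comes first and every polygon has consecutive vertices. The same operation permutes the other polygons arbitrarily. Each of them can also be rotated, by sliding its first vertex to a point just after its last. This proves the claim.

Fix a placement of $E$. A splitting can be performed in any placement, and it yields a placement. By the claim, after some slides we can also perform any given merger. At a birth we occupy an unused point, and at a death we vacate a point. So for each cell we can start at the fixed placement, perform all its events, and slide back to the fixed placement. We also slide each vertex other than $o$ of the fixed placement away and back once.

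\emph{Step 3: the movies.} Altogether only finitely many points of $A$ are used. Thicken them to black arcs. A placement now gives a picture, with one black region for each polygon and a small black region for each unused point. Splittings and mergers become moves, while births and deaths do not change the picture.

A slide from $x$ to $x'$ is realized by two moves. Let $y'$ be the midpoint of the small region at $x'$. Merge this region into the boundary arc of $Q$ next to $x$, on the side facing $x'$; say this arc has sign $\epsilon$. The points $x,y',x'$ are now consecutive. Then split off a small region containing $x$ and $y'$, by a move of sign $-\epsilon$. If we regard the first small region as newly born and the second as dying, the effect on the cell is to put a zigzag in the suture through $x$. This does not change the cell.

It follows that $B^\circ$ is obtained from the cyclic union of the cells by attaching a product $1$-handle for each interval of time during which a black arc is unused. Refilling the drilled arc at $o$ attaches the $2$-handle in the definition of $M(\mathbf a)$. Every other black arc is unused at some time in each movie. This gives (2), and with \eqref{eq:drill} it gives (1).

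The part of $B^\circ$ swept out by one movie differs from its cell by product pieces, so it satisfies $\chi(R_+)=\chi(R_-)$. Here $\chi(R_\epsilon)$ is $N$ minus the number of moves of sign $\epsilon$. This gives (3).
\end{proof}

\subsection{Crossingless matchings}

A \emph{matching} on a disk with $2m$ marked points is a system of $m$ disjoint arcs joining them in pairs, up to isotopy. It has $m+1$ complementary regions, each with a sign coming from the boundary labels. Let $k(\mu)$ be the number of positive regions of $\mu$. It takes every value from $1$ to $m$. Two matchings are \emph{partners} if they form a single circle when drawn on the two hemispheres of the doubled disk. Let $\rho\mu$ be the result of rotating $\mu$ backward by one marked point, so that $k(\rho\mu)=m+1-k(\mu)$.

\begin{lemma}\label{lem:matchings}
The matchings $\mu$ and $\rho\mu$ are partners. If $k(\mu)+k(\nu)=m+1$, then there is a sequence
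\[
\mu=\mu_1,\ \nu_1,\ \mu_2,\ \nu_2,\ \dots,\ \mu_l,\ \nu_l=\nu
\]
in which consecutive matchings are partners.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=1$ being trivial. Replace a marked point $x$ by three consecutive points $x_1,x_2,x_3$. For a matching $\lambda$, define $\lambda^\uparrow$ by moving the end at $x$ to $x_1$ and joining $x_2$ to $x_3$. Define $\lambda^\downarrow$ by moving that end to $x_3$ and joining $x_1$ to $x_2$. If $\lambda$ and $\lambda'$ are partners, then so are $\lambda^\uparrow$ and $(\lambda')^\downarrow$. For $m\geq2$, every matching has an outermost arc, and so is of the form $\lambda^\uparrow$. Since $\rho(\lambda^\uparrow)=(\rho\lambda)^\downarrow$, the first statement follows.

Write $\mu\approx\mu'$ if the two matchings are joined by a chain of partners with an even number of steps. By the first statement, $\mu\approx\rho^2\mu$, and it suffices to show that $k(\mu)=k(\mu')$ implies $\mu\approx\mu'$.

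If all outermost regions of a matching are negative, then each positive region is bounded by at least two arcs, so $2k\leq m$. If all are positive, then likewise $2k\geq m+2$. Hence $\mu$ and $\mu'$ have outermost regions of a common sign. After applying a power of $\rho^2$ to one of them, we have $\mu=\lambda^\uparrow$ and $\mu'=(\lambda')^\uparrow$ at the same point, with $k(\lambda)=k(\lambda')$. By induction $\lambda\approx\lambda'$. Apply $\uparrow$ and $\downarrow$ alternately to the terms of a chain between them.
\end{proof}

\subsection{Filling a white region}

Let $V$ be a white region with $m$ chords, viewed as a disk with $2m$ marked points. Any matching $\mu$ on $V$ pairs the midpoints of chords with the white arcs. There is a sequence of $m-1$ moves that splits $V$ into $m$ small regions, each containing one pair of $\mu$. Indeed, an outermost arc of $\mu$ joins a white arc to the midpoint of one of the two neighboring chords. A move between these two chords splits off a small region, and its sign decides which of the two midpoints this region receives. Now continue by induction.

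Given partners $\mu$ and $\nu$, we \emph{fill $V$ with $(\mu,\nu)$} by inserting into the movie the sequence of moves for $\mu$, followed by the reverse of the sequence for $\nu$. This returns to the original picture. It has the following effects.

\emph{On the white side}, decompose $W^\circ$ along the $m$ small regions present in the middle of the filling. The result is the old $W^\circ$ cut along $V$, with sutures $\mu$ on the copy of $V$ that ends the earlier part, and sutures $\nu$ on the copy that begins the later part.

\emph{On the black side}, a ball is added. It is a thickened copy of $V$, with the $m$ small white regions left out. It is attached to the old $B$ along the $m$ disks swept out by the old chords of $V$ during the filling. Each of these disks meets $K$ twice, at the midpoint of its chord before and after the filling. Decomposing along them gives back the old $B$, together with a ball whose sutures consist of $\mu$ on one face, $\nu$ on the other, and $2m$ arcs joining corresponding endpoints. Since $\mu$ and $\nu$ are partners, this ball is trivial. So filling does not change the equivalence class of $B$.

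\begin{proof}[Proof of Theorem \ref{thm:braiding}]
Start with the movies of Lemma \ref{lem:black}. To each movie associate a directed graph. It has a trivalent vertex for each move, and an edge for each maximal interval of time during which a white region is unaffected by moves. The edges present at the beginning or the end of the movie have loose ends. The regions containing a given white arc form a path, and these paths cover the graph. The paths of two neighboring white arcs meet when the black arc between them bounds a small region. So the graph is connected, by Lemma \ref{lem:black}(2).

We look for an integer $k(V)$ on each edge $V$ such that
\begin{equation}\label{eq:flow}
k(V)=k(V')+k(V'')-\delta
\end{equation}
whenever $V'$ and $V''$ merge into $V$, or $V$ splits into $V'$ and $V''$. Here $\delta=1$ for a merger of sign $+$ and for a splitting of sign $-$, and $\delta=0$ otherwise. There are equally many mergers and splittings, and equally many moves of each sign. Hence there are as many mergers of sign $+$ as splittings of sign $-$. So \eqref{eq:flow} asks for a flow on a connected graph with prescribed divergences whose sum is zero. It has an integer solution $k_0$ that vanishes on the edges with loose ends.

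Choose an integer $L$ greater than all the values of $|k_0|$ in all the movies. Insert $2L$ new black arcs into every white arc, each bounding a small region that takes part in no move. This adds trivial balls to $B$ and does not change the graphs. A white region $V$ that had $j(V)$ chords now has $m(V)=(2L+1)j(V)$ chords. Since $j$ is additive at each vertex,
\[
k(V)=k_0(V)+Lj(V)
\]
still solves \eqref{eq:flow}, and $1\leq k(V)\leq m(V)$. Its values at the loose ends depend only on the corresponding regions of $\mathcal P$.

Next we choose, for each edge $V$, a \emph{first} matching $\mu_V$ and a \emph{last} matching $\nu_V$ with
\begin{equation}\label{eq:counts}
k(\mu_V)=m(V)+1-k(V),\qquad k(\nu_V)=k(V).
\end{equation}
When two marked disks are joined along arcs of sign $\epsilon$, matchings on them combine into one matching, in which two regions of sign $\epsilon$ have been fused.
\begin{itemize}
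\item[-] At a merger, choose any $\nu_{V'}$ and $\nu_{V''}$ satisfying \eqref{eq:counts}. By \eqref{eq:flow} they combine into a matching $\nu$ with $k(\nu)=k(V)$. Put $\mu_V=\rho\nu$.
\item[-] At a splitting, choose any $\mu_{V'}$ and $\mu_{V''}$ satisfying \eqref{eq:counts}. They combine into a matching $\mu$ with
\[
k(\mu)=m(V)+2-k(V')-k(V'')-(1-\delta)=m(V)+1-k(V).
\]
Put $\nu_V=\rho\mu$.
\item[-] For each white region $V$ of $\mathcal P$, fix a matching $\nu$ with $k(\nu)=k(V)$. In every movie, use $\rho\nu$ as the first matching of the corresponding incoming edge, and $\nu$ as the last matching of the corresponding outgoing edge.
\end{itemize}
For each edge $V$, Lemma \ref{lem:matchings} gives a chain of partners $\mu_V=\mu_1,\nu_1,\dots,\mu_l,\nu_l=\nu_V$. Fill $V$ successively with $(\mu_1,\nu_1),\dots,(\mu_l,\nu_l)$. Let $w_a$ be the band word of the resulting movie for $H_a$.

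Consider any concatenation of these movies. Its black side is still equivalent to $M(\mathbf a)$. Decompose $W^\circ$ along the small regions in the middle of every filling. This leaves a ball between any two consecutive fillings on an edge, a ball around each vertex, and a ball for each white region at each junction between movies. On every one of these balls the sutures are formed by two partners. So all the balls are trivial.

By \eqref{eq:drill}, $W$ is equivalent to a trivial ball, and is therefore a product $R_-\times[-1,1]$. It is connected, because every white region of the unfilled movie still occurs at some time, and these regions connect all the white arcs. Hence $R_-=R(w_{a_1}\cdots w_{a_n})$ is connected, and $S^3(R_-)\cong B$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Patterns and band words}

Recall that $c(p)$ counts the $\cF$-free cyclic words that match $p$.

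\begin{theorem}\label{thm:general}
Let $\cF$ be decidable in linear space. There are band words $w_a$ and $w_a'$, for $a\in\{0,1,\star\}$, on the same number of strands and with connected surfaces, which have the following property. Let $p$ be a pattern of length $n\geq2$, let $w=w_{p_1}\cdots w_{p_n}$, and let $w'$ be the same product with at least one factor primed. Then
\[
r(w')-r(w)=2c(p).
\]
This remains true after doubling any letters in $w$ and in $w'$.
\end{theorem}

\begin{proof}
Identify $M(\Gamma_p)$ with $F\times[-1,1]$ as in Subsection \ref{ssec:diagram}, and remove a disk from the center of $P_t$. This creates one new suture, and attaching a $2$-handle along it restores $M(\Gamma_p)$.

For each $i$, cut the surface along an arc that runs from the new hole to $\partial F$ and leaves $P_t$ between the corners belonging to the indices $i$ and $i+1$. Cut it also along a short arc across the neck at each corner shared by a clause of $\Phi_i$ and a vertex of index $i+1$, taking these arcs transverse to the lines. The products of these arcs with $[-1,1]$ are marked disks. By \eqref{eq:sutures}, for each $i$ they form a copy of the same union $E$, independent of $p$ and $n$. Let $e_0$ be the marked point on the new suture. Reversing the orientation of the manifold if necessary, we may assume that it is axial.

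These disks cut the manifold into $n$ pieces. The $i$th piece contains the polygons of index $i$ and a sector of $P_t$, and it depends only on $p_i$. It is a thickened surface with boundary, so after attaching product $1$-handles to make it connected, it is a handlebody. It has $\chi(R_+)=\chi(R_-)$, because a cyclic union of copies of it is balanced. We have thus found cells $H_0,H_1,H_\star$ whose chain along $p$ is equivalent to $M(\Gamma_p)$.

Define cells $H_0',H_1',H_\star'$ in the same way, but with one more disk removed from the interior of the sector of $P_t$. A chain containing at least one primed cell is equivalent to $M(\Gamma_p')$. Apply Theorem \ref{thm:braiding} to these six cells. The result follows from Proposition \ref{prop:sutured}, Theorem \ref{thm:top} and Lemma \ref{lem:double}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For a pattern or binary word $p=p_1\cdots p_n$, put
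\[
\widehat p=110\;p_10\;p_20\cdots p_n0\;1110.
\]
The set $\cF=\{\widehat x : x\text{ is binary and }x\notin\cL\}$ is decidable in linear space. Let $x$ be a binary word, and suppose that some $\widehat y$ is a factor of the cyclic word $\widehat x$ and is no longer than $\widehat x$. Since $1110$ occurs only once, $\widehat y$ is a suffix of $\widehat x$. It begins with an occurrence of $11$ disjoint from the final $111$, so it is all of $\widehat x$. Hence $\widehat x$ is $\cF$-free if and only if $x\in\cL$, and $c(\widehat p)$ is the number of words in $\cL$ that match $p$.

Apply Theorem \ref{thm:general} to $\cF$. Let $\omega_a$ be the word $w_aw_0$ with every letter doubled. Starting from $w_1^3w_0w_1^2w_0$ and $w_1'w_1^2w_0w_1^2w_0$, double letters as in Lemma \ref{lem:double} to obtain braids $\zeta$ and $\zeta'$ whose closures are knots. Since the $\omega_a$ are pure, the closures of $\zeta\omega_p$ and $\zeta'\omega_p$ are knots as well. Up to cyclic rotation and doubling, these are the words $w$ and $w'$ of Theorem \ref{thm:general} for the pattern $\widehat p$.
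\end{proof}

\subsection{Powers, decidability and complexity}

\begin{proof}[Proof of Corollary \ref{cor:function}]
Choose a positive integer $d$ with $2^d\geq C$. Let $\cL$ consist of the words of length $dn$, $n\geq1$, that represent an integer in $[0,f(n))$. This set is decidable in linear space. Apply Theorem \ref{thm:main} and put $\omega=\omega_\star^d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:undecidable}]
Let $\cL$ consist of the words $e10^n$ such that $e$ encodes a Turing machine with a binary tape which halts on the empty tape within $n$ steps. This set is decidable in linear space. Apply Theorem \ref{thm:main} and put $\omega=\omega_0$. The braids $\zeta\omega_{e1}$ and $\zeta'\omega_{e1}$ can be computed from $e$, and
\[
r(\zeta\omega_{e1}\omega^n)=r(\zeta'\omega_{e1}\omega^n)\quad\text{for all }n\geq0
\]
holds exactly when the machine $e$ never halts.
\end{proof}

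\begin{proof}[Proof of Corollary \ref{cor:pspace}]
The set $\cL$ of true quantified Boolean formulas is $\PSPACE$-complete and is decidable in linear space \cite{SM}. By Theorem \ref{thm:main}, a binary word $x$ lies outside $\cL$ exactly when $r(\zeta\omega_x)=r(\zeta'\omega_x)$. These braid words are obtained from $x$ by a fixed substitution. Since $\PSPACE$ is closed under complements, the problem is $\PSPACE$-hard.

For the upper bound, convert a braid word to a grid diagram of polynomial size $m$. The fully blocked grid complex has $m!$ generators, and its gradings and matrix entries are computable in polynomial time. Its homology is $\HFK$ tensored with $m-1$ copies of a two-dimensional space supported in Alexander gradings $0$ and $-1$ \cite{MOS}, so it has the same top group. The rank of a $k\times k$ matrix over $\F_2$ is computable in space $O(\log^2k)$ \cite{Mul,Bor}. Recomputing entries when they are needed, we find $r$ in polynomial space.
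\end{proof}

\subsection{Periodic knots}

\begin{proof}[Proof of Theorem \ref{thm:periodic}]
Double letters in the words $w_\star$ and $w_\star'$ of Theorem \ref{thm:general} to obtain braids $\omega$ and $\omega'$ whose closures are knots. The pattern $\star^n$ gives the formula.

For the last statement, let $\vartheta=(\sqrt5-1)/2$. Let $\cF$ consist of the words, of any length $\ell\geq1$, in which the number of ones is neither $\lfloor\vartheta\ell\rfloor$ nor $\lceil\vartheta\ell\rceil$. This set is decidable in linear space.

Suppose that an $\cF$-free cyclic word has length $n$ and contains $k$ ones. Averaging over its factors of length $\ell$ gives
\begin{equation}\label{eq:farey}
\lfloor\vartheta\ell\rfloor\leq k\ell/n\leq\lceil\vartheta\ell\rceil\qquad\text{for }1\leq\ell\leq n.
\end{equation}
Conversely, if \eqref{eq:farey} holds, then the cyclic word $x_i=\lfloor(i+1)k/n\rfloor-\lfloor ik/n\rfloor$ is $\cF$-free, since each of its factors of length $\ell$ contains $\lfloor k\ell/n\rfloor$ or $\lceil k\ell/n\rceil$ ones.

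Condition \eqref{eq:farey} says that $k/n$ is one of the two neighbors of $\vartheta$ among the fractions with denominator at most $n$. Let $f_j\leq n<f_{j+1}$ be consecutive Fibonacci numbers. The two neighbors have reduced denominators $f_j$ and $f_{j-1}$, and $f_{j+1}\leq\min(2f_j,3f_{j-1})$. So for $n\geq2$ we have $r((\omega')^n)\neq r(\omega^n)$ exactly when $n$ is a Fibonacci number or twice a Fibonacci number.

The Fibonacci sequence is periodic modulo $N$, so it contains infinitely many terms congruent to $1$. Hence the set of $k$ with $r((\omega')^{kN+1})\neq r(\omega^{kN+1})$ is infinite and has density zero. By the Skolem--Mahler--Lech theorem \cite{Lech}, the zero set of a linear recurrence sequence in characteristic zero is the union of a finite set and finitely many arithmetic progressions. So the difference of our two sequences satisfies no linear recurrence, and the same is true of at least one of the two.
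\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} T. Bates and A. Parikh, \emph{A note on the knot Floer homology of freely 2-periodic knots and their quotients}, arXiv:2606.21834.

\bibitem{BF} J. Birman and E. Finkelstein, \emph{Studying surfaces via closed braids}, J. Knot Theory Ramifications \textbf{7} (1998).

\bibitem{BKL} J. Birman, K. H. Ko and S. J. Lee, \emph{A new approach to the word and conjugacy problems in the braid groups}, Adv. Math. \textbf{139} (1998).

\bibitem{Bor} A. Borodin, \emph{On relating time and space to size and depth}, SIAM J. Comput. \textbf{6} (1977).

\bibitem{Bur} B. Burton, \emph{The HOMFLY-PT polynomial is fixed-parameter tractable}, arXiv:1712.05776.

\bibitem{CK} M. Crichigno and T. Kohler, \emph{Clique homology is $\mathsf{QMA}_1$-hard}, Nat. Commun. \textbf{15} (2024).

\bibitem{Gab} D. Gabai, \emph{Detecting fibred links in $S^3$}, Comment. Math. Helv. \textbf{61} (1986).

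\bibitem{Ghi} P. Ghiggini, \emph{Knot Floer homology detects genus-one fibred knots}, Amer. J. Math. \textbf{130} (2008).

\bibitem{GMS} J. Gonz\'alez-Meneses, P. M. G. Manch\'on and M. Silvero, \emph{A geometric description of the extreme Khovanov cohomology}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{148} (2018).

\bibitem{GKMP} P. Gopalan, P. Kolaitis, E. Maneva and C. Papadimitriou, \emph{The connectivity of Boolean satisfiability: computational and structural dichotomies}, SIAM J. Comput. \textbf{38} (2009).

\bibitem{Hen} K. Hendricks, \emph{Localization of the link Floer homology of doubly-periodic knots}, J. Symplectic Geom. \textbf{13} (2015).

\bibitem{HKM} K. Honda, W. Kazez and G. Mati\'c, \emph{The contact invariant in sutured Floer homology}, Invent. Math. \textbf{176} (2009).

\bibitem{J1} A. Juh\'asz, \emph{Holomorphic discs and sutured manifolds}, Algebr. Geom. Topol. \textbf{6} (2006).

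\bibitem{J2} A. Juh\'asz, \emph{Floer homology and surface decompositions}, Geom. Topol. \textbf{12} (2008).

\bibitem{KS} T. Kelom\"aki and D. Sch\"utz, \emph{On computational complexity of Khovanov homology}, arXiv:2601.02119.

\bibitem{LC} P. Lambert-Cole, \emph{Twisting, mutation and knot Floer homology}, Quantum Topol. \textbf{9} (2018).

\bibitem{Lech} C. Lech, \emph{A note on recurring series}, Ark. Mat. \textbf{2} (1953).

\bibitem{LP} H. Lewis and C. Papadimitriou, \emph{Symmetric space-bounded computation}, Theoret. Comput. Sci. \textbf{19} (1982).

\bibitem{Li} S. Y. Li, \emph{Fixed-parameter tractable computation of Reshetikhin--Turaev knot polynomials via tensor networks}, arXiv:2606.29662.

\bibitem{Lip} R. Lipshitz, \emph{A cylindrical reformulation of Heegaard Floer homology}, Geom. Topol. \textbf{10} (2006).

\bibitem{LOT} R. Lipshitz, P. Ozsv\'ath and D. Thurston, \emph{Bordered Heegaard Floer homology}, Mem. Amer. Math. Soc. \textbf{254} (2018).

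\bibitem{MOS} C. Manolescu, P. Ozsv\'ath and S. Sarkar, \emph{A combinatorial description of knot Floer homology}, Ann. of Math. \textbf{169} (2009).

\bibitem{MS} H. Morton and H. Short, \emph{Calculating the 2-variable polynomial for knots presented as closed braids}, J. Algorithms \textbf{11} (1990).

\bibitem{Mul} K. Mulmuley, \emph{A fast parallel algorithm to compute the rank of a matrix over an arbitrary field}, Combinatorica \textbf{7} (1987).

\bibitem{Ni} Y. Ni, \emph{Knot Floer homology detects fibred knots}, Invent. Math. \textbf{170} (2007).

\bibitem{OSalt} P. Ozsv\'ath and Z. Szab\'o, \emph{Heegaard Floer homology and alternating knots}, Geom. Topol. \textbf{7} (2003).

\bibitem{OSgenus} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and genus bounds}, Geom. Topol. \textbf{8} (2004).

\bibitem{OSknot} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. \textbf{186} (2004).

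\bibitem{OSbord} P. Ozsv\'ath and Z. Szab\'o, \emph{Kauffman states, bordered algebras, and a bigraded knot invariant}, Adv. Math. \textbf{328} (2018).

\bibitem{PV} I. Petkova and V. V\'ertesi, \emph{Combinatorial tangle Floer homology}, Geom. Topol. \textbf{20} (2016).

\bibitem{PS} J. Przytycki and M. Silvero, \emph{Khovanov homology, wedges of spheres and complexity}, arXiv:2305.18648.

\bibitem{Ras} J. Rasmussen, \emph{Floer homology and knot complements}, Ph.D. thesis, Harvard University, 2003.

\bibitem{Rud} L. Rudolph, \emph{Braided surfaces and Seifert ribbons for closed braids}, Comment. Math. Helv. \textbf{58} (1983).

\bibitem{SM} L. Stockmeyer and A. Meyer, \emph{Word problems requiring exponential time}, Proc. 5th ACM Symposium on Theory of Computing, 1973.

\bibitem{Wro} M. Wrochna, \emph{Reconfiguration in bounded bandwidth and tree-depth}, J. Comput. System Sci. \textbf{93} (2018).

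\end{thebibliography}

\end{document}
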